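\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3.2cm]{geometry}

\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem*{conj*}{Conjecture}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\BB}{\mathscr{B}}
\newcommand{\QQ}{\mathscr{Q}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wtil}{\widetilde}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Lie}{\operatorname{Lie}}

\title[On the non-degeneracy of extended $p$-adic heights]{On the non-degeneracy of extended $p$-adic heights\\ at primes of split toric reduction}
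\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an abelian variety over $\Q$ with split toric reduction at $p$. The $p$-adic height pairing of Mazur--Tate--Teitelbaum on the extended Mordell--Weil group of $A$ is expected to be non-degenerate. We prove that it is non-degenerate over $\Z$: its kernel on either side consists of torsion elements. No assumption is made on the dimension, the rank, or the endomorphisms of $A$. The stronger assertion of non-degeneracy over $\Q_p$ is not proved.

The result is deduced from a transcendence theorem for the rigid analytic trivialisation of the Poincar\'e bundle. For Tate curves, this is a companion for Jacobi's theta function of the Mahler--Manin theorem on the $j$-function.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The N\'eron--Tate height is positive definite, so a rational point of infinite order is never orthogonal to all the others. For $p$-adic heights there is no positivity to appeal to. Schneider \cite{Sc} conjectured that the cyclotomic height pairing is non-degenerate nonetheless. Outside the theory of complex multiplication, even the question whether a rational point of infinite order can lie in its kernel is difficult.

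At a prime of split multiplicative reduction, the pairing which enters the $p$-adic Birch and Swinnerton-Dyer conjecture is defined on a larger group, containing the Tate periods as well as the rational points \cite{MTT}. The same question for this group is non-trivial already for elliptic curves of rank zero. There it asks whether the $\mathcal L$-invariant can vanish, and it was answered in \cite{BDGP}.

In this paper we answer it in every rank and every dimension.

\subsection{The conjecture}
Fix a prime $p$ and an embedding $\Qb\subset\C_p$, and normalise the $p$-adic logarithm by $\log_p p=0$. Let $A/\Q$ be an abelian variety with \emph{split toric reduction} at $p$: the identity component of the special fibre of its N\'eron model is a split torus. Let $A'$ be the dual of $A$.

\subsubsection*{The extended Mordell--Weil group}
There are rigid analytic uniformisations
\[
\pi\colon T\to T/M=A^{\rm an},\qquad \pi'\colon T'\to T'/M'=A'^{\,\rm an}
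\]
by split tori over $\Q_p$, where the period lattices $M$, $M'$ have rank $\dim A$. Put
\[
A^\dagger(\Q):=\pi^{-1}(A(\Q))\subset T(\Q_p).
\]
This is an extension of $A(\Q)$ by $M$. We define $A'^\dagger(\Q)$ in the same way. A polarisation $\lambda\colon A\to A'$ lifts to a homomorphism $T\to T'$, still denoted by $\lambda$.

\subsubsection*{The pairing}
Mazur, Tate and Teitelbaum \cite[Chapter II]{MTT} define a bilinear pairing
\[
\wtil h\colon A^\dagger(\Q)\times A'^\dagger(\Q)\to\Q_p,
\]
which we recall in \S\ref{sec:pairing}. On $M\times M'$ it is, up to sign, the logarithm of the period matrix. When that block is invertible, its Schur complement is Schneider's height on $A(\Q)\times A'(\Q)$; see \cite{MTT,We}. The following statement would therefore be a consequence of Schneider's conjecture and of the expected non-vanishing of $\mathcal L$-invariants. For elliptic curves it is equivalent to Schneider's conjecture.

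\begin{conj*}[ND]
The $\Q_p$-bilinear extension of $\wtil h$ is non-degenerate.
\end{conj*}

\subsection{Results}
Our main result is the part of Conjecture (ND) which concerns vectors with rational coordinates.

\begin{theoA}\label{thmA}
Let $A/\Q$ be an abelian variety with split toric reduction at $p$, and let $\lambda$ be a polarisation of $A$. If $x\in A^\dagger(\Q)$ has infinite order, then $\wtil h(x,\,\cdot\,)$ is not identically zero on $M'+\Z\lambda(x)$.

Consequently the left and right kernels of $\wtil h$ are the torsion subgroups of $A^\dagger(\Q)$ and $A'^\dagger(\Q)$.
\end{theoA}

For example, let $E/\Q$ be an elliptic curve of rank one with Tate period $q$, and let $u\in\Q_p^\times$ lift a point of infinite order. If Schneider's conjecture fails for $E$, the radical of $\wtil h$ is spanned by the vector $u-(\log_pu/\log_pq)\,q$, in additive notation. By Theorem \ref{thmA}, this can only happen if $\log_pu/\log_pq$ is irrational.

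\subsubsection*{A transcendence theorem}
Let $\PP$ be the Poincar\'e bundle on $A\times A'$. Its pull-back to $T\times T'$ has a canonical trivialisation $\tau$, which supplies the local term of $\wtil h$ at $p$. We say that a vector in a fibre of $\PP$ is \emph{algebraic} if it is a $\Qb$-point of the total space.

\begin{theoA}\label{thmB}
Let $A/\Qb$ be an abelian variety with toric reduction at the place given by $\Qb\subset\C_p$. Let $\pi\colon T\to A^{\rm an}$ be its uniformisation and $\lambda$ a polarisation. Let $\mu\colon\Gm\to T$ be a non-trivial cocharacter, let $\alpha\in\C_p^\times$ be of infinite order, and put $t=\mu(\alpha)$. Then
\[
\alpha,\qquad \pi(t),\qquad \tau(t,\lambda t)
\]
are not all algebraic.
\end{theoA}

In dimension one this can be stated in terms of classical functions. For $q\in\C_p$ with $0<|q|<1$, let $E_4(q)$, $E_6(q)$ be the Eisenstein series with constant term $1$, let $j(q)$ be the modular invariant, and put
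\begin{align*}
\wp(u,q)&:=\frac1{12}+\sum_{n\in\Z}\frac{q^nu}{(1-q^nu)^2}-2\sum_{n\ge1}\frac{q^n}{(1-q^n)^2},\\
\Theta(u,q)&:=\frac{(1-u)^2}{u}\prod_{n\ge1}\frac{(1-q^nu)^2(1-q^nu^{-1})^2}{(1-q^n)^4}.
\end{align*}

\begin{theoA}\label{thmC}
Let $q\in\C_p$ with $0<|q|<1$, and let $u\in\C_p^\times-q^{\Z}$ be of infinite order. Then at least one of the four numbers
\[
j(q),\qquad u,\qquad \frac{E_4(q)}{E_6(q)}\,\wp(u,q),\qquad \frac{E_6(q)}{E_4(q)}\,\Theta(u,q)
\]
is transcendental.
\end{theoA}

\subsubsection*{Outline of proofs}
If $x$ is orthogonal to all the periods, a power of $x$ has the form $\mu(p)$ for a cocharacter $\mu$. If $x$ is also orthogonal to $\lambda(x)$, then $\tau(x,\lambda x)$ is algebraic. This reduces Theorem \ref{thmA} to Theorem \ref{thmB}.

From a counterexample to Theorem \ref{thmB} we construct in \S\ref{sec:group} a semi-abelian variety $G$ of toric rank two, with an algebraic point $\gamma$ lying on an analytic image of $\Gm$. We consider $(2B+1)^2$ sections of a fixed line bundle on $G$, and the matrix of their Taylor coefficients at the powers of $\gamma$. A zero estimate shows that this matrix has a non-zero maximal minor.

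In \S\ref{sec:det} we expand the same sections in Laurent series along $\Gm$. Up to a very small $p$-adic error, the matrix has rank $o(B^2)$. The minor is then too small to satisfy the product formula.

\subsection{Miscellaneous remarks}

\subsubsection*{What is not proved}
Theorem \ref{thmA} falls short of Conjecture (ND), since it does not exclude a radical spanned by vectors with irrational $p$-adic coordinates. In particular it does not prove Schneider's conjecture in rank one. Likewise, one expects that if $j(q)$ and the third number in Theorem \ref{thmC} are algebraic, then each of the other two is transcendental. Our argument uses the algebraicity of both at once.

\subsubsection*{Earlier work}
For elliptic curves and $x\in M$, Theorem \ref{thmA} is due to Barr\'e-Sirieix, Diaz, Gramain and Philibert \cite{BDGP}. Their theorem is used in our proof and is not reproved by it.

For elliptic curves over $\Q$ with complex multiplication, Bertrand \cite{Be84} showed that the $p$-adic height of a point of infinite order is non-zero. Generic non-vanishing in families of CM abelian varieties is proved in \cite{BD}. These results do not meet ours, as CM varieties have potentially good reduction. The non-vanishing of $p$-adic logarithms of points is treated in \cite{BSW}. For the present status of the problem for heights, see the introduction of \cite{AKS}. For transcendence questions about theta functions, see \cite{Be97}.

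\subsubsection*{On the method}
The proof is a variant of the method of Gel'fond and Schneider on commutative algebraic groups, with multiplicities in all directions as in Waldschmidt \cite{Wa}. We use the interpolation determinants of Laurent \cite{La}. The use of Laurent expansions on Tate curves as a substitute for the period $2\pi i$ goes back to Bertrand \cite{Be76}.

The zero estimate follows the argument of Philippon \cite{Ph}, in a geometric form close to that of Nakamaye \cite{Na}. We prove the case we need. The group $G$ is a non-split extension, and it is essential that the degree may be large along its torus while staying bounded along its abelian quotient.

\section{Foundations}

We collect the facts on metrics and uniformisations which will be used, and we recall the definition of $\wtil h$.

\subsection{Metrics and uniformisation}\label{sec:metrics}
Let $A$ be an abelian variety over a number field $k\subset\Qb$. The rigidified Poincar\'e bundle is a biextension. Thus it is equipped with compatible isomorphisms
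\begin{equation}\label{biext}
\PP_{x_1+x_2,x'}\cong\PP_{x_1,x'}\otimes\PP_{x_2,x'},\qquad
\PP_{x,x_1'+x_2'}\cong\PP_{x,x_1'}\otimes\PP_{x,x_2'}.
\end{equation}

\subsubsection*{Canonical metrics}
For a place $v$ of $k$, let $\C_v$ be the completion of an algebraic closure of $k_v$. There is a canonical metric $\|\cdot\|_v$ on $\PP$ over $\C_v$ with the following properties (see \cite[\S9.5]{BG} and \cite{MT}).
\begin{enumerate}
\item The isomorphisms \eqref{biext} are isometries.
\item If $v$ is archimedean, the metric is continuous. If $v$ is finite, its ratio to the metric defined by a fixed projective integral model is bounded above and away from zero. The two metrics coincide for almost all $v$.
\item If $v$ is finite, the norm of a non-zero $k$-rational vector is a rational power of the residue characteristic.
\end{enumerate}

\subsubsection*{Uniformisation}
Let $v_0$ be the place of $k$ defined by $k\subset\C_p$, and suppose that $A$ has split toric reduction at $v_0$. Then the pull-back of $\PP$ to $T\times T'$ has a unique nowhere vanishing analytic section $\tau$ which is multiplicative in each variable with respect to \eqref{biext}. For $m'\in M'$, the rigidification identifies $\tau(\,\cdot\,,m')$ with a character of $T$. This gives an isomorphism between $M'$ and the character group of $T$. For these facts see \cite{BL} and \cite[Chapter II]{MTT}.

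Fix a basis $(\chi_i)$ of the characters of $T$, and put $\langle s\rangle:=\max_i\big|\log|\chi_i(s)|\big|$ for $s\in T(\C_p)$.

\begin{lemm}\label{growth}
Let $\lambda$ be a polarisation, let $\vartheta$ be a global section of $({\rm id},\lambda)^*\PP$, and define an analytic function $\theta$ on $T$ by $\vartheta(\pi s)=\theta(s)\,\tau(s,\lambda s)$. Then there is a constant $c$ such that
\[
\log|\theta(s)|\le c\,(1+\langle s\rangle^2)\qquad\text{for all }s\in T(\C_p).
\]
\end{lemm}

\begin{proof}
The norm of $\vartheta$ is bounded on $A(\C_p)$. So it suffices to bound the absolute value of $\phi(s):=\log\|\tau(s,\lambda s)\|_{v_0}$. By property (2), $\phi$ is bounded on the affinoid $\langle s\rangle\le\log p$. By property (1), $\phi(s^m)=m^2\phi(s)$. Every $s$ is an $m^{\rm th}$ power of a point of that affinoid for some $m\le1+\langle s\rangle/\log p$, and the lemma follows.
\end{proof}

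We will use the following transcendence result.

\begin{theo}[\cite{BDGP}]\label{steph}
If $q\in\C_p$ is algebraic and $0<|q|<1$, then $j(q)$ is transcendental.
\end{theo}

\subsection{The extended height pairing}\label{sec:pairing}
Suppose that $k=\Q$. Let $x\in A^\dagger(\Q)$ and $x'\in A'^\dagger(\Q)$, and choose a non-zero rational vector $e\in\PP_{\pi x,\pi'x'}$. Up to a sign, which depends on conventions and plays no role here, the pairing of \cite{MTT} is
\begin{equation}\label{defh}
\wtil h(x,x')=\log_p\big(e/\tau(x,x')\big)+\sum_{\ell\ne p}\log_p\|e\|_\ell .
\end{equation}
The sum runs over the primes and has finitely many non-zero terms, and $\log_p(\ell^a):=a\log_p\ell$ for $a\in\Q$. The right-hand side is independent of $e$ by unique factorisation. It is bilinear because both $\tau$ and the metrics are compatible with \eqref{biext}.

\section{An auxiliary semi-abelian variety}\label{sec:group}

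From here to the end of \S\ref{sec:proofB}, we work in the situation of Theorem \ref{thmB} and assume, for a contradiction, that
\[
\alpha,\qquad P:=\pi(t),\qquad \eps:=\tau(t,\lambda t)
\]
are all algebraic. Replacing $\lambda$ by $3\lambda$ replaces $\eps$ by its cube. We may therefore assume that the symmetric line bundle $L:=({\rm id},\lambda)^*\PP$ is very ample.

\subsection{The group and its subgroups}
Let $A_0$ be the Zariski closure of $\pi\mu(\C_p^\times)$ in $A_{\C_p}$. It is the closure of a non-trivial divisible subgroup, hence a non-zero abelian subvariety. Like every abelian subvariety of $A_{\C_p}$, it is defined over $\Qb$. It contains $P$.

\begin{lemm}\label{nontors}
If $f\colon A_0\to C$ is a surjective homomorphism onto a non-zero abelian variety over $\Qb$, then $f(P)$ has infinite order.
\end{lemm}

\begin{proof}
The analytic homomorphism $f\pi\mu\colon\Gm\to C$ has Zariski dense image. Suppose that it kills $\alpha^n$ for some $n\ne0$.

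If $|\alpha|=1$, its kernel has infinitely many points in the affinoid $|u|=1$. It is then constant, which contradicts density.

If $|\alpha|\ne1$, we may assume that $|\alpha^n|<1$. The map then factors through the Tate curve $\Gm/\alpha^{n\Z}$. The induced homomorphism is algebraic by rigid GAGA, and it has dense image, so it is an isogeny onto $C$. Hence $j(\alpha^n)$ is algebraic, contrary to Theorem \ref{steph}.
\end{proof}

Let $\BB:=({\rm id}\times\lambda)^*\PP$ on $A\times A$, so that $L_x=\BB_{x,x}$ and $\eps\in\BB_{P,P}$. Let $\QQ$ be the line bundle on $A_0$ with fibres
\[
\QQ_x:=\BB_{x,P}\otimes\BB_{P,x}.
\]
For $x\in A_0$ and $j\in\Z$, the laws \eqref{biext} give isomorphisms
\begin{equation}\label{cube}
L_{x+jP}\cong L_x\otimes\QQ_x^{\,j}\otimes\BB_{P,P}^{\,j^2},
\end{equation}
which are isometries at every place. They also make the complement $\QQ^\times$ of the zero section into a commutative group, an extension of $A_0$ by $\Gm$. Put
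\[
G:=\QQ^\times\times\Gm,\qquad d:=\dim G,\qquad \gamma:=(\eps^{\otimes2},\alpha)\in G(\Qb).
\]
We write $G$ multiplicatively. We denote by $\rho\colon G\to A_0$ the projection, whose kernel is $\Gm^2$.

\begin{lemm}\label{subgroups}
Let $H\ne G$ be a connected algebraic subgroup of $G$ over $\Qb$.
\begin{enumerate}
\item The image of $\gamma$ in $G/H$ has infinite order.
\item If $H$ contains no non-trivial torus, then $H$ is trivial.
\end{enumerate}
\end{lemm}

\begin{proof}
We first show that the restriction of $\QQ$ to any non-zero abelian subvariety $A_1\subset A_0$ has infinite order. By \eqref{cube} with $j=1$, its class is the image of $P$ under the composite $A_0\to A_0'\to A_1'$ of the polarisation attached to $L|_{A_0}$ and the restriction map. This composite is surjective, so Lemma \ref{nontors} applies.

For part 1, if $\rho(H)\ne A_0$ we apply Lemma \ref{nontors} to $A_0/\rho(H)$. If $\rho(H)=A_0$, then $G/H$ is a non-trivial torus, so $H$ is killed by a non-trivial character $\chi$ of $G$. The restriction of $\chi$ to $\QQ^\times$ is homogeneous of some degree $a$ on the fibres, and thus trivialises $\QQ^a$. It follows that $a=0$. The restriction then factors through $A_0$ and is trivial. So $\chi$ is a non-zero power of the projection to $\Gm$, and $\chi(\gamma)$ is a non-zero power of $\alpha$.

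For part 2, the semi-abelian variety $H$ is an abelian variety, and $H\to\rho(H)$ is an isogeny. The pull-back of $\QQ$ to $H$ has a nowhere vanishing section. Therefore $\QQ|_{\rho(H)}$ has finite order, which forces $\rho(H)=0$.
\end{proof}

\subsection{Theta functions}
Fix $\vartheta\in H^0(A,L)$, defined over $\Qb$, with $\vartheta(0)\ne0$. For $j,n\in\Z$ we define a section $F_{j,n}$ of $\rho^*L$ on $G$. If $y=(y_1,y_2)\in G$ and $x=\rho(y)$, set
\begin{equation}\label{defF}
F_{j,n}(y):=y_2^{\,n}\cdot\vartheta(x+jP)\otimes y_1^{-j}\otimes\eps^{-j^2}\quad\in L_x,
\end{equation}
using \eqref{cube}. This section is defined over $\Qb$, because $P$ and $\eps$ are algebraic. It does not vanish above $x=-jP$, and it is an eigenvector of weight $(-j,n)$ for the action of $\Gm^2$. In particular the $F_{j,n}$ are linearly independent. The rational functions
\[
f_{j,n}:=F_{j,n}/F_{0,0}
\]
are regular wherever $\vartheta\circ\rho$ does not vanish, and so at the identity.

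Let $\theta$ be the function attached to $\vartheta$ in Lemma \ref{growth}. Consider the analytic homomorphism
\[
\Pi\colon\pi^{-1}(A_0)\times\Gm^2\to G,\qquad (s,w_1,w_2)\mapsto\big(w_1\cdot\tau(s,\lambda t)\otimes\tau(t,\lambda s),\ w_2\big).
\]
It is a local isomorphism, and $\gamma=\Pi(t,1,\alpha)$. Since $\tau$ is bimultiplicative, we have
\begin{equation}\label{Funif}
F_{j,n}\big(\Pi(s,w_1,w_2)\big)=\theta(st^j)\,w_1^{-j}w_2^{\,n}\cdot\tau(s,\lambda s).
\end{equation}

\begin{lemm}\label{shift}
Let $b\in\Z$, and let $F=\sum c_{j,n}F_{j,n}$ be a finite sum with algebraic coefficients. The order of vanishing of $F$ at $\gamma^b$ equals the order of vanishing of $\sum c_{j,n}\,\alpha^{bn}f_{j+b,n}$ at the identity.
\end{lemm}

\begin{proof}
Let $y=\Pi(s,w_1,w_2)$ be near the identity. By \eqref{Funif},
\[
F(\gamma^by)=\Big(\sum c_{j,n}\,\alpha^{bn}f_{j+b,n}(y)\Big)\cdot\theta(s)\,w_1^{\,b}\cdot\tau(st^b,\lambda(st^b)).
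\]
The factors outside the sum do not vanish at $(s,w_1,w_2)=(1,1,1)$.
\end{proof}

\subsection{A zero estimate}
All varieties in this subsection are over $\Qb$. We start with a standard form of B\'ezout's inequality.

\begin{lemm}\label{bezout}
Let $X$ be a smooth projective variety of dimension $d$, let $\NN$ be a nef line bundle on $X$, and let $W\subset H^0(X,\NN)$ be a non-zero subspace. Let $Y_1,\dots,Y_m$ be distinct irreducible components of the base locus of $W$, all of codimension $\delta$. Suppose that every element of $W$ vanishes to order at least $S$ along each $Y_i$. Then
\[
S^\delta\sum_{i=1}^m(\NN^{d-\delta}\cdot Y_i)\le(\NN^d).
\]
\end{lemm}

\begin{proof}
Blow up the base ideal, and let $E$ be the exceptional divisor. Then $\NN_1:=\NN(-E)$ is globally generated. As $\NN$ and $\NN_1$ are nef,
\[
(\NN^d)\ \ge\ (\NN^d)-(\NN^{d-\delta}\NN_1^{\delta})=\sum_{a=0}^{\delta-1}(\NN^{d-1-a}\NN_1^{a}\cdot E)\ \ge\ (\NN^{d-\delta}\NN_1^{\delta-1}\cdot E).
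\]
Every component of $E$ contributes a non-negative amount to the last term. Those which map onto $Y_i$ contribute together $e_i\,(\NN^{d-\delta}\cdot Y_i)$, where $e_i$ is the Samuel multiplicity of the base ideal at the generic point of $Y_i$ \cite[\S4.3]{Fu}. The local ring at that point is regular of dimension $\delta$, and the base ideal lies in the $S^{\rm th}$ power of its maximal ideal. Hence $e_i\ge S^\delta$.
\end{proof}

\begin{prop}\label{zero}
There is a constant $c_0$ with the following property. Let $B,S\ge1$ be integers, and let $F$ be a non-zero $\Qb$-linear combination of the $F_{j,n}$ with $|j|,|n|\le B$. Suppose that
\[
\ord_{\gamma^b}F>dS\qquad\text{for all }0\le b\le dB.
\]
Then $S\le c_0$ or $S^d\le c_0B$.
\end{prop}

\begin{proof}
\emph{A compactification.}
Let $X\to A_0$ be the $\mathbf P^1\times\mathbf P^1$-bundle compactifying $G$. Write $Z=Z_1+Z_2$ for the boundary divisor, where $Z_i$ is the sum of the divisors $0$ and $\infty$ of the $i^{\rm th}$ factor. These two divisors are disjoint, and they are numerically equivalent because $\QQ$ is algebraically trivial. So $Z_i$ is nef and $Z_i^2$ is numerically trivial. The line bundle
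\[
\NN:=\rho^*L^{2}\otimes\mathscr O(BZ)
\]
is therefore nef, and $(\NN^d)\le c_0B^2$ for a constant $c_0$ independent of $B$. A section of $\rho^*L^2$ on $G$ whose $\Gm^2$-weights lie in $[-B,B]^2$ extends to a section of $\NN$ on $X$.

\emph{A subgroup.}
For $0\le i\le d$, consider the closed subset
\[
X_i:=\{y\in G:\ \ord_{\gamma^by}F>iS\ \text{ for all }0\le b\le iB\}.
\]
We have $G\ne X_0\supset\dots\supset X_d\ni1$. Hence $\dim X_i=\dim X_{i+1}$ for some $i<d$. Fix such an $i$, and an irreducible component $V$ of $X_{i+1}$ of this dimension. Let $H\ne G$ be the identity component of the stabiliser of $V$, and put
\[
Y:=\{y\in G:\ yV\subset X_i\}.
\]
For $y\in Y$, the translate $yV$ is one of the finitely many components of $X_i$. So $Y$ is a finite union of cosets of $H$. It contains the cosets $\gamma^bH$ for $0\le b\le B$, and these are distinct by Lemma \ref{subgroups}.

\emph{Equations for $Y$.}
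Since $L$ is symmetric, the theorem of the cube gives an isomorphism $L_{x+x'}\otimes L_{x-x'}\cong L_x^2\otimes L_{x'}^2$ of line bundles on $A_0\times A_0$. For $a\in G(\Qb)$ and $\eta\in H^0(A_0,L)$, we may thus view
\[
(y,z)\mapsto F(yaz)\otimes\eta\big(\rho(y)-\rho(az)\big)
\]
as a section of $L^2_{\rho(y)}\otimes L^2_{\rho(az)}$. Trivialise the second factor near $z=1$, and expand in local parameters at $z=1$. The coefficients $R_{a,\eta,\sigma}$, for $\sigma\in\N^d$, are sections of $\rho^*L^2$ in the variable $y$. Their weights lie in $[-B,B]^2$, so they extend to sections of $\NN$. For $y_0\in G(\Qb)$ and $m\ge0$ they have two properties.
\begin{enumerate}
\item[(i)] The $R_{a,\eta,\sigma}$ vanish at $y_0$ for all $\eta$ and all $|\sigma|\le m$ if and only if $\ord_{y_0a}F>m$. This uses that $L$ has no base points.
\item[(ii)] If $\ord_{y_0a}F>m+S$, then each $R_{a,\eta,\sigma}$ with $|\sigma|\le m$ vanishes to order $>S$ at $y_0$.
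\end{enumerate}
Let $W$ be the span of the $R_{a,\eta,\sigma}$ with $|\sigma|\le iS$ and $a\in\gamma^bV(\Qb)$ for some $0\le b\le iB$. By (i), the base locus of $W$ meets $G$ exactly in $Y$. By (ii) and the inclusion $V\subset X_{i+1}$, every element of $W$ vanishes to order $>S$ along $\gamma^bH$ for $0\le b\le B$.

\emph{Conclusion.}
Let $h_1$ be the dimension of the maximal torus of $H$, let $h_2:=\dim\rho(H)$, and let $\delta:=d-h_1-h_2\ge1$. Let $Y_b$ be the closure of $\gamma^bH$ in $X$. The classes $Z$ and $\rho^*L$ are nef, $Z$ is ample on the fibres of $X\to A_0$, and $L$ is ample on $A_0$. Therefore
\[
(\NN^{h_1+h_2}\cdot Y_b)\ \ge\ B^{h_1}\big(Z^{h_1}(\rho^*L)^{h_2}\cdot Y_b\big)\ \ge\ B^{h_1}.
\]
Lemma \ref{bezout} now gives $S^\delta B^{1+h_1}\le c_0B^2$. If $h_1\ge1$, this implies $S\le c_0$. If $h_1=0$, then $H$ is trivial by Lemma \ref{subgroups}, so $\delta=d$ and $S^d\le c_0B$.
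\end{proof}

\section{Proofs of the main theorems}\label{sec:det}

\subsection{An interpolation determinant}
Fix local parameters $\xi=(\xi_1,\dots,\xi_d)$ of $G$ at the identity, defined over $\Qb$. Let $k$ be a number field over which $A$, $A_0$, $\lambda$, $P$, $\eps$, $\alpha$, $\vartheta$ and $\xi$ are defined, and such that the reduction of $A$ at $v_0$ is split.

Let $N$ be a large integer, and put
\begin{equation}\label{params}
S:=N^2,\qquad B:=N^{2d-1},\qquad\text{so that}\qquad S^{d}=NB,\qquad S^{d-1}=B/N.
\end{equation}
All constants below are independent of $N$.

We define a matrix $\mathbf M$ with entries in $k$. Its rows are indexed by the pairs $(b,\sigma)$ with $0\le b\le dB$, $\sigma\in\N^d$ and $|\sigma|\le dS$. Its columns are indexed by the pairs $(j,n)$ with $|j|,|n|\le B$. The entries are
\[
\mathbf M_{(b,\sigma),(j,n)}:=\text{the coefficient of $\xi^\sigma$ in }\alpha^{bn}f_{j+b,n}.
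\]
The number of columns is $J:=(2B+1)^2$. For $N>c_0$, Lemma \ref{shift}, Proposition \ref{zero} and \eqref{params} show that the columns are linearly independent. We choose a non-zero $J\times J$ minor
\[
\Delta\in k^\times
\]
of $\mathbf M$. We will bound it first at all places, and then more carefully at $v_0$.

\begin{prop}\label{allplaces}
For each place $v$ of $k$ there is a constant $c_v\ge0$, equal to $0$ for almost all $v$, such that every entry of $\mathbf M$ has $v$-adic absolute value at most $\exp(c_vB^2)$.
\end{prop}

\begin{proof}
Since \eqref{cube} is an isometry, \eqref{defF} gives
\[
|f_{j,n}(y)|_v=\|\vartheta(x+jP)\|_v\cdot\|\vartheta(x)\|_v^{-1}\cdot\|y_1\|_v^{-j}\cdot\|\eps\|_v^{-j^2}\cdot|y_2|_v^{\,n}.
\]
The first factor is bounded independently of $x$ and $j$. For almost all $v$ it is at most $1$, and $\|\eps\|_v=1$.

Choose $0<r_v\le1$ and a neighbourhood $U_v$ of the identity in $G(\C_v)$ which $\xi$ identifies with the open polydisc of radius $r_v$. We take it so small that
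\[
\|\vartheta(x)\|_v^{-1},\qquad\|y_1\|_v^{\pm1},\qquad|y_2|_v^{\pm1}
\]
are bounded on $U_v$. For almost all $v$ we can take for $U_v$ the residue disc of the identity in a smooth model of $G$. Then $r_v=1$, and the displayed quantities are equal to $1$.

It follows that $f_{j,n}$ is analytic on $U_v$ and bounded there by $\exp(c_v'(1+j^2+|n|))$, with $c_v'=0$ for almost all $v$. By Cauchy's inequalities,
\[
|\mathbf M_{(b,\sigma),(j,n)}|_v\le|\alpha|_v^{bn}\cdot r_v^{-|\sigma|}\cdot\exp\big(c_v'(1+(j+b)^2+|n|)\big).
\]
Each of $|bn|$, $|\sigma|$, $(j+b)^2$ and $|n|$ is at most $(d+1)^2B^2$, and the proposition follows.
\end{proof}

\begin{prop}\label{atp}
There is a constant $c_1$ with the following property. For every integer $\Lambda\ge1$, and every $N$ which is sufficiently large in terms of $\Lambda$,
\[
\log|\Delta|_{v_0}\le(c_1-\Lambda/2)\,JB^2.
\]
\end{prop}

\begin{proof}
\emph{A chart adapted to the curve.}
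Consider the cocharacter $\psi(u):=(\mu(u),1,u)$ of $T\times\Gm^2$. Its image lies in $\pi^{-1}(A_0)\times\Gm^2$, and $\Pi\psi(\alpha)=\gamma$. We use $\Pi$ to identify $\Lie G_{\C_p}$ with a subspace of $\Lie(T\times\Gm^2)$. Complete the tangent vector of $\psi$ to a basis of this subspace by vectors $e_1,\dots,e_{d-1}$. For small $z=(z_1,\dots,z_{d-1})$, write
\[
\exp\Big(\sum z_ie_i\Big)=\big(s(z),w_1(z),w_2(z)\big).
\]
Then $(z_0,z)\mapsto\Pi\big(\psi(1+z_0)\exp(\sum z_ie_i)\big)$ is an analytic chart of $G$ at the identity.

Choose $r'<1$ in $|\C_p^\times|$ so small that the following hold on the closed polydisc $|z_0|,|z|\le r'$:
\begin{itemize}
\item the exponential converges;
\item $\langle s(z)\rangle=0$ and $|w_1(z)|=|w_2(z)|=1$;
\item $|\theta(\mu(1+z_0)s(z))|=|\theta(1)|$.
\end{itemize}
The coordinates $z_0,\dots,z_{d-1}$ are power series in $\xi$ without constant term. Choose $r<1$ in $|\C_p^\times|$ such that they converge and are bounded by $r'$ for $|\xi|\le r$.

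\emph{Laurent expansions.}
For $|j|,|n|\le B$, the function
\[
\Phi_{j,n}(u,z):=\theta\big(\mu(u)\,t^j\,s(z)\big)\,w_1(z)^{-j}\,\big(u\,w_2(z)\big)^n=\sum_{\nu\in\Z}\ \sum_{\kappa\in\N^{d-1}}a_{j,n}(\nu,\kappa)\,u^\nu z^\kappa
\]
is analytic on $\Gm\times\{|z|\le r'\}$. Put $\varrho:=\big(1+d\,\big|\log|\alpha|\big|\big)B$. On the annulus $\big|\log|u|\big|\le\varrho$ we have $\langle\mu(u)t^js(z)\rangle=O(B)$. So Lemma \ref{growth} gives $\log|\Phi_{j,n}|\le c_2B^2$ there, for a constant $c_2$. By Cauchy's inequalities,
\begin{equation}\label{laurent}
|a_{j,n}(\nu,\kappa)|\,r'^{\,|\kappa|}\le\exp\big(c_2B^2-\varrho|\nu|\big).
\end{equation}

In our chart, \eqref{Funif} gives
\[
\alpha^{bn}f_{j+b,n}=\omega_b\cdot\Phi_{j,n}\big(\alpha^b(1+z_0),z\big),\qquad\text{where}\quad\omega_b:=\frac{w_1(z)^{-b}}{\theta(\mu(1+z_0)s(z))}.
\]
The factor $\omega_b$ does not depend on $(j,n)$. Let $C_{b,\sigma}(\nu,\kappa)$ be the coefficient of $\xi^\sigma$ in $\omega_b\,\alpha^{b\nu}(1+z_0)^\nu z^\kappa$. Then
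\begin{equation}\label{factor}
\mathbf M_{(b,\sigma),(j,n)}=\sum_{\nu\in\Z}\ \sum_{|\kappa|\le dS}C_{b,\sigma}(\nu,\kappa)\,a_{j,n}(\nu,\kappa).
\end{equation}
The terms with $|\kappa|>dS$ are absent because $z^\kappa$ vanishes to order at least $|\kappa|$ at $\xi=0$.

By Cauchy's inequalities again,
\[
|C_{b,\sigma}(\nu,\kappa)|\le|\theta(1)|^{-1}\,|\alpha|^{b\nu}\,r'^{\,|\kappa|}\,r^{-dS}.
\]
We have $|\alpha|^{b\nu}\le\exp((\varrho-B)|\nu|)$ and $S\le B^2$. Together with \eqref{laurent}, this gives a constant $c_1$ such that
\begin{equation}\label{term}
|C_{b,\sigma}(\nu,\kappa)\,a_{j,n}(\nu,\kappa)|\le\exp\big(c_1B^2-B|\nu|\big).
\end{equation}

\emph{The approximate rank.}
Write $\mathbf M=\mathbf M'+\mathbf M''$, where $\mathbf M'$ collects the terms of \eqref{factor} with $|\nu|\le\Lambda B$. By \eqref{term}, the entries of $\mathbf M'$ are bounded by $\exp(c_1B^2)$, and those of $\mathbf M''$ by $\exp((c_1-\Lambda)B^2)$.

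Each pair $(\nu,\kappa)$ contributes a matrix of rank at most one. Hence, by \eqref{params},
\[
\operatorname{rank}\mathbf M'\le(2\Lambda B+1)(dS+1)^{d-1}\le3\Lambda(d+1)^{d-1}B^2/N.
\]
This is at most $J/2$ once $N$ is large in terms of $\Lambda$.

Now expand $\Delta$ by multilinearity in the columns. A term with more than $J/2$ columns taken from $\mathbf M'$ is zero. Every other term has at least $J/2$ columns taken from $\mathbf M''$, so its absolute value is at most $\exp((c_1-\Lambda/2)JB^2)$. The ultrametric inequality completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}\label{sec:proofB}
Normalise each $|\cdot|_v$ to extend the usual absolute value on $\Q$, and let $n_v$ be the local degree of $k$ at $v$. By Proposition \ref{allplaces}, we have $\log|\Delta|_v\le c_vJB^2$ at the finite places, and $\log|\Delta|_v\le c_vJB^2+J\log J$ at the archimedean ones. At $v_0$ we use Proposition \ref{atp} instead. The product formula gives
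\[
0=\frac1{JB^2}\sum_vn_v\log|\Delta|_v\ \le\ \sum_{v\ne v_0}n_vc_v+[k:\Q]\,\frac{\log J}{B^2}+n_{v_0}\Big(c_1-\frac\Lambda2\Big).
\]
The constants $c_v$ and $c_1$ depend neither on $\Lambda$ nor on $N$, and $\log J\le3B^2$. If we first choose $\Lambda$ large and then $N$ large, the right-hand side is negative. This contradiction shows that $\alpha$, $P$ and $\eps$ cannot all be algebraic. \qed

\subsection{Proof of Theorems \ref{thmA} and \ref{thmC}}

\subsubsection*{Proof of Theorem \ref{thmA}}
Let $x\in A^\dagger(\Q)\subset T(\Q_p)$ have infinite order, and suppose that it is orthogonal to $M'$ and to $\lambda(x)$.

For $m'\in M'$ we may take for $e$ in \eqref{defh} the rigidification of $\PP_{\pi x,0}$, which has norm $1$ at every place. This gives
\[
0=\wtil h(x,m')=-\log_p\tau(x,m').
\]
The $\tau(\,\cdot\,,m')$ are all the characters of $T$. The kernel of $\log_p$ on $\Q_p^\times$ is the product of $p^\Z$ and a finite group. So for some $m\ge1$ we have
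\[
t:=x^m=\mu(p)
\]
for a cocharacter $\mu$ of $T$. It is non-trivial because $x$ has infinite order.

By bilinearity, $\wtil h(t,\lambda t)=0$. Let $e$ be a non-zero rational vector in the fibre of $\PP$ at $(\pi t,\lambda\pi t)$. By \eqref{defh} and property (3) of \S\ref{sec:metrics}, a positive multiple of $\log_p(e/\tau(t,\lambda t))$ is the logarithm of a non-zero rational number. The kernel of $\log_p$ consists of algebraic numbers, so $e/\tau(t,\lambda t)$ is algebraic.

Thus $p$, $\pi(t)$ and $\tau(t,\lambda t)$ are all algebraic, contrary to Theorem \ref{thmB}. This proves the first assertion. Torsion elements pair trivially with everything, so the left kernel is the torsion subgroup. The statement on the right kernel follows by exchanging $A$ and $A'$. \qed

\subsubsection*{Proof of Theorem \ref{thmC}}
Suppose that the four numbers are algebraic. The values $E_4=E_4(q)$ and $E_6=E_6(q)$ are $p$-adic units. Choose $\Omega\in\C_p$ with $\Omega^2=E_6/E_4$. Since $E_4^3/E_6^2=j(q)/(j(q)-1728)$, the elliptic curve
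\[
E\colon\quad Y^2=4X^3-\frac{E_4}{12\,\Omega^4}\,X+\frac{E_6}{216\,\Omega^6}
\]
is defined over $\Qb$. Tate's uniformisation $\pi\colon\Gm\to E^{\rm an}$ satisfies
\[
X(\pi s)=\Omega^{-2}\wp(s,q),\qquad \pi^*(dX/Y)=\Omega\,ds/s.
\]
In particular $\pi(u)$ is algebraic.

Let $\lambda$ be the principal polarisation, so that $({\rm id},\lambda)^*\PP\cong\mathscr O(2[0])$. Let $\vartheta$ be a section over $\Qb$ with divisor $2[0]$, and let $\theta$ be as in Lemma \ref{growth}. The functions $\theta$ and $\Theta(\,\cdot\,,q)$ have the same divisor on $\Gm$. Hence
\[
\theta(s)=c\,s^m\,\Theta(s,q)
\]
for some $c\in\C_p^\times$ and $m\in\Z$.

The vector $\tau(1,1)$ is the rigidification, and $\Theta(s,q)\sim(s-1)^2$ as $s\to1$. So the leading term of $\vartheta$ at the origin is $c\,(ds/s)^{\otimes2}$. This leading term is defined over $\Qb$, which means that $c\in\Qb^\times\Omega^2$.

It follows that $\theta(u)$ is algebraic. It is non-zero because $u\notin q^\Z$. Then $\tau(u,\lambda u)=\theta(u)^{-1}\vartheta(\pi u)$ is algebraic as well. This contradicts Theorem \ref{thmB} for $\mu={\rm id}$ and $\alpha=u$. \qed

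\end{document}
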